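\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
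\newcommand{\Win}{\Omega_{\rm in}}
\newcommand{\Wout}{\Omega_{\rm out}}

\begin{document}

\title{Purely elastic and factorised scattering in the two-dimensional massless Sinh--Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the massless Sinh--Gordon model on the plane, defined by its probabilistic path integral with $\gamma\in(0,\sqrt2)$, is integrable in the sense of scattering theory. A collision of particles from isolated mass shells preserves their number, masses and rapidities with probability one. The $n$-body $S$-matrix is a product of unitary two-body $S$-matrices that satisfy the Yang--Baxter equation.

The proof rests on two further results. We show that the model is asymptotically complete. We also use Gaussian multiplicative chaos to construct a conserved charge of spin three, and show that it is strictly positive on every particle.
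\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Sinh--Gordon model and Gaussian multiplicative chaos}

The massless Sinh--Gordon model is the Euclidean field theory with formal law
\[
\exp\Big(-\int\big(\tfrac1{4\pi}|\nabla\ph|^2+2\mu\cosh(\gamma\ph)\big)\,d^2z\Big)\,D\ph .
\]
Its interaction is a sum of two Gaussian multiplicative chaos (GMC) measures. This was used in \cite{GGV} to construct the model on a cylinder, and by Barashkov, Oikarinen and Wong \cite{BOW} to bound its free energy on large tori. The latter authors single out two major problems: the mass gap in infinite volume, and a rigorous account of integrability. Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD} solved the first for $\gamma<\sqrt2$; see \cite{ABHZ} for the hierarchical model. This article concerns the second problem, for the measure constructed in \cite{ABBD}.

\subsection{Integrability and scattering}

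A massive field theory in two dimensions is called integrable if its scattering is purely elastic and factorises into two-body collisions \cite{ZZ}. For the Sinh--Gordon model this property is the premise of the bootstrap, which predicts the two-body amplitude \cite{VG}
\begin{equation}\label{conj}
\frac{\sinh\theta-i\sin\pi B}{\sinh\theta+i\sin\pi B},\qquad B=\frac{\gamma^2}{4+\gamma^2}.
\end{equation}

In the physics literature one finds conserved currents of higher spin by conformal perturbation theory \cite{Zam}, and deduces factorisation by displacing wave packets with their charges \cite{SW,Iag,Par}. That argument takes three things for granted. The currents must exist beyond perturbation theory, their charges must not vanish on the particles, and the outcome of a collision must again consist of particles.

The last property is asymptotic completeness. For models defined by a Lagrangian, the published results cover the two- and three-particle energy ranges of weakly coupled $P(\ph)_2$ \cite{SZ,CD}; see \cite{DyG} for the general problem. The rigorous integrable theories of \cite{Lec,KS} take the $S$-matrix as input, and they are not known to agree with the path integral. We prove all three properties from the path integral.

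\subsection{Main results}

Throughout, $\gamma\in(0,\sqrt2)$, $\mu>0$ and $Q=\frac2\gamma+\frac\gamma2$. Let $\cH$ be the Hilbert space of the model, with vacuum $\Omega$, energy $H$ and momentum $P$. Put $P_\pm=H\pm P$ and $M=(P_+P_-)^{1/2}$, and let $m>0$ be the mass gap. In terms of the rapidity $\theta$ we have $\Omega^\perp=L^2(d\theta;\fh)$ and $P_\pm=Me^{\pm\theta}$, with $M$ acting on $\fh$.

Let $\Sigma$ be the set of eigenvalues of $M$ on $\fh$, and let $\cH_{\rm pp}\subset\Omega^\perp$ be the corresponding one-particle space. The set $\mathcal T$ of thresholds consists of the sums of at least two elements of $\overline\Sigma$. The Haag--Ruelle wave operators $\Win,\Wout$ map the bosonic Fock space over $\cH_{\rm pp}$ to $\cH$. They are defined in Section \ref{sec:HR}, and on isolated mass shells they are the usual ones \cite{Ara}.

We first show that every state consists of particles.

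\begin{theorem}\label{thm:AC}
The operators $\Win$ and $\Wout$ are unitary. The set $\overline\Sigma$ is countable. Outside $\mathcal T$ the eigenvalues of $M$ have finite multiplicity and do not accumulate.
\end{theorem}

In particular the spectrum of $M$ in $[m,2m)$ consists of isolated eigenvalues, and $m$ is one of them. We write $\fh_1\subset\fh$ for the corresponding subspace. It carries all isolated mass shells.

The next result provides the hidden symmetry.

\begin{theorem}\label{thm:charge}
The field $T_4=(\partial\ph)^4+(Q^2+1)(\partial^2\ph)^2$ exists and satisfies a conservation law $\bar\partial T_4=\partial\Theta_4$. Its charge $I_3$ is bounded on states of bounded energy, and
\[
\Win^*I_3\Win=\Wout^*I_3\Wout=d\Gamma(cP_+^3).
\]
Here $d\Gamma$ denotes second quantisation. The operator $c$ acts boundedly on each eigenspace of $M$ in $\fh$, and $\la e,ce\ra>0$ for $e\ne0$.
\end{theorem}

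For the main result, identify the $n$-particle space over the isolated shells with $L^2(\{\theta_1>\dots>\theta_n\};\fh_1^{\otimes n})$.

\begin{theorem}\label{thm:main}
The scattering operator $S=\Wout^*\Win$ maps this space onto itself for every $n$. It acts there as multiplication by the lexicographically ordered product
\[
\prod_{i<j}S_{ij}(\theta_i-\theta_j),
\]
where $S_{ij}(\theta)$ is one and the same unitary operator on $\fh_1\otimes\fh_1$, acting on the factors $i$ and $j$. This operator commutes with $M\otimes1$ and $1\otimes M$, and for almost all $\theta,\theta'>0$
\[
S_{12}(\theta)S_{13}(\theta+\theta')S_{23}(\theta')=S_{23}(\theta')S_{13}(\theta+\theta')S_{12}(\theta).
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm:AC} is proved by the convexity method of Graf and Yafaev \cite{Gra,Yaf,DeG}. That method is not available for general relativistic dispersion relations \cite{DyG}. It applies here because Lorentz invariance makes the centre of energy of an isolated cluster move uniformly. The currents in Theorem \ref{thm:charge} are those of \cite{Zam}, and the new input is a non-perturbative remainder estimate, Lemma \ref{lem:spin}. The last step follows the idea of Shankar and Witten \cite{SW}.
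\end{remark}

\subsection{Outlook}

We do not compute the two-body amplitude, and we do not prove that there is only one kind of particle. These two statements are what separates Theorems \ref{thm:AC} and \ref{thm:main} from the full $S$-matrix predicted by \eqref{conj}. Stable particles of mass at least $2m$ are not expected to exist. If they do, Theorem \ref{thm:main} shows that the lighter ones never produce them. The condition $\gamma<\sqrt2$ enters through \cite{ABBD} and through one GMC moment bound in Section \ref{sec:currents}.

\section{States of bounded energy}

\subsection{Preliminaries}

We write points of $\R^2$ as $(t,x)$ or as $z=x-it$, and $\vartheta$ denotes the reflection $t\mapsto-t$. On $\delta\Z^2\cap(-L,L)^2$, with zero boundary values, consider the measure proportional to
\[
\exp\Big(-\frac1{4\pi}\sum_{z\sim w}(\ph(z)-\ph(w))^2-2\mu\delta^{\gamma Q}\sum_z\cosh\gamma\ph(z)\Big)d\ph .
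\]
As $\delta\to0$ it converges to the Dirichlet Gaussian free field (GFF) weighted by $e^{-\cM((-L,L)^2)}$, where
\[
\cM=\cM_++\cM_-,\qquad \cM_\pm=\mu'\lim_{r\to0}r^{\gamma^2/2}e^{\pm\gamma\ph_r}\,d^2z .
\]
Here $\ph_r=\ph*\rho_r$ for a radial mollifier $\rho$ supported in the unit disc, and $\mu'$ is a constant multiple of $\mu$. Besides the Griffiths and FKG inequalities we use the following results.
\begin{enumerate}
\item[(a)] \cite[Corollaries 2.2 and 2.3]{ABBD} The limit $L\to\infty$ exists, satisfies the Osterwalder--Schrader axioms and has a mass gap. Uniformly in the cutoffs, $\ph(f)$ is sub-Gaussian with variance at most $C\|f\|_2^2$, and the two-point function decays exponentially.
\item[(b)] \cite[Section 3]{ABBD} For lattice Sinh--Gordon measures with any ferromagnetic quadratic part, $\Cov(\ph(z),\ph(w))$ in an arbitrary external field is at most its value in zero field.
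\item[(c)] \cite{Har} Weighting a centred Gaussian measure by an even log-concave function does not increase the expectation of a convex function.
\end{enumerate}

An observable $F$ in $\{t\ge0\}$ defines a vector $[F]\in\cH$ with $\|[F]\|^2=\E[\overline{\vartheta F}F]$. Let $\nu$ be the law of the time-zero field, so that $L^2(\nu)\subset\cH$. We write $E_\Lambda=1_{[0,\Lambda]}(H)$ and $\cH_\Lambda=E_\Lambda\cH$.

By (a), observables in two half-planes at distance $D$ have correlation at most $e^{-mD}$. Hence joint cumulants $\kappa(F_1,\dots,F_n)$ of local observables with all moments decay exponentially in their spatial diameter.

The Wick product ${:}F_1\cdots F_n{:}$ is the derivative $\partial_{\lambda_1}\cdots\partial_{\lambda_n}$ at $0$ of $e^{\sum\lambda_iF_i}/\E e^{\sum\lambda_iF_i}$. An expectation containing Wick products is the usual sum over partitions of products of cumulants, with no block inside a single Wick product. For local functions $\psi_i$ of the time-zero field and a spacing $l>0$, put
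\[
\sT(\psi_1,\dots,\psi_n)f=\sum_{x\in(l\Z)^n}f(x)\,{:}\psi_1(x_1)\cdots\psi_n(x_n){:}\,.
\]
By Schur's test this operator is bounded from $\ell^2$ to $L^2(\nu)$. For fixed supports it depends continuously on the $\psi_i\in\bigcap_qL^q$.

\subsection{Polynomials and hypercontractivity}

Part (iii) below is an analogue, without a small parameter, of a result of \cite{GJS}. Let $\ph^l$ be the average of $\ph(0,\cdot)$ over $[0,l]$.

\begin{proposition}\label{prop:poly}
\begin{enumerate}
\item[(i)] We have $\cH=L^2(\nu)$.
\item[(ii)] For every $q<\infty$ there is $\tau$ such that $e^{-\tau H}$ is bounded from $L^2(\nu)$ to $L^q(\nu)$.
\item[(iii)] For every $\Lambda$ there are $n_0$ and $l$ such that $E_\Lambda\sT$ maps onto $\cH_\Lambda$, where $\sT=\bigoplus_{n\le n_0}\sT(\ph^l,\dots,\ph^l)$.
\end{enumerate}
\end{proposition}

On the lattice, let $X=(\delta^{1/2}\ph(0,x))_x$, and let $\la\cdot\ra_{u,y}$ be the measure tilted by $e^{y\cdot X-u|X|^2/2}$. Put $Y_u=uX+W_u$ with an independent Brownian motion $W$. Then $\la\cdot\ra_{u,Y_u}$ is the conditional law given $Y_u$. Let $A^{-1}$ be the covariance of $X$ under the GFF, and put $B=(1+A)^{-1}$. Tensors carry the Hilbert--Schmidt norm.

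\begin{lemma}\label{lem:lattice}
The following hold for bounded real $F$, uniformly in $\delta$, $L$, $u\ge0$ and $y$.
\begin{enumerate}
\item[(i)] Under $\la\cdot\ra_{u,y}$ we have $\Cov X\le C_0$ and $\Ent(g(X)^2)\le C\la\nabla g\cdot B\nabla g\ra$. For $n\ge1$ and every tensor $f$,
\[
|f\cdot\nabla_y^n\la F\ra_{u,y}|\le C_n\Var_{u,y}(F)^{1/2}\,|(B^{1/2})^{\otimes n}f| .
\]
\item[(ii)] If $F$ depends on $\{t\ge\tau\}$, then $\Cov_{u,y}(\vartheta F,F)\le(1+2\pi u\tau)^{-1}\Var_{u,y}F$.
\item[(iii)] For all $s,\eps>0$ there are $n_0$ and $C$ such that
\[
\E\big[\E[F|Y_s]^2\big]\le\eps\,\E F^2+C\sum_{n\le n_0}|\nabla_y^n\la F\ra_{0,0}|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
A function $f$ on the line with zero mean on each interval of the grid $l\Z$ is the divergence of a planar field of squared norm at most $Cl|f|^2$. Hence $f\cdot Bf\le Cl|f|^2$. By Lemma \ref{lem:lattice}(i), averaging $\nabla_y^n\la F\ra_{0,0}$ over these intervals changes it by at most $C_n\sqrt l\,\|F\|_2$. The averages are multiples of the cumulants $\kappa(F,\ph^l(x_1),\dots,\ph^l(x_n))$, which are the entries of $\sT^*F$.

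Let $F$ depend on $\{t\ge\tau\}$ and let $g$ be another observable. Apply part (ii) of the lemma to $F$ with $u=s$ large, and part (iii) to $F-g$. For suitable $n_0,l,C$ depending on $\eps$ and $\tau$, we get
\begin{equation}\label{key}
\E[\vartheta F\,F]^{1/2}\le\|g\|_2+\eps(\|F\|_2+\|g\|_2)+C\|\sT^*(F-g)\| .
\end{equation}
For bounded Lipschitz cylinder functions this passes to the limit. As $\delta\to0$ the last norm is a finite sum. As $L\to\infty$ the cumulants decay uniformly, by (a), truncation and the covariance inequality for FKG measures \cite{New}. By density \eqref{key} then holds in $L^2$.

Taking $g=\E[F|\ph(0,\cdot)]$ and $\eps\to0$ gives $\|[F]\|\le\|g\|_2$. Since $g$ is the projection of $[F]$ onto $L^2(\nu)$, this proves (i). For real $\Phi\in\cH_\Lambda$ take $g=0$ and $F=(e^H\Phi)(\ph(1,\cdot))$. For small $\eps$ we obtain $\|\Phi\|\le C\|\sT^*\Phi\|$, which is (iii).

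For (ii), take $s=1/(2\pi\tau)\ge1$ and $Z=\E[F|Y_s]$ on the lattice. Lemma \ref{lem:lattice}(ii) gives $\|F-Z\|_2\le\|F-\vartheta F\|_2$. Since $\Cov_{s,y}X\le1/s$, we have $|\nabla_yZ|^2\le s^{-1}\Var_{s,y}F$. The law of $Y_s$ has log-Sobolev constant at most $Cs^2$, so $\Ent(Z^2)\le Cs\|F-\vartheta F\|_2^2$. For bounded $V$ with $\E e^V\le1$, the entropy inequality yields
\[
\E[F^2V]\le C\tau^{-1}\|F-\vartheta F\|_2^2+2\|V\|_\infty\|F\|_2\|F-\vartheta F\|_2 .
\]
This also passes to the limit. Let $F=\Phi(\ph(\tau,\cdot))$, let $V$ be a function of the same field, and send $\tau\to0$. We find $\Ent_\nu(\Phi^2)\le C\la\Phi,H\Phi\ra$. By (i), $e^{-\tau H}$ is a symmetric Markov semigroup, so Gross's theorem \cite[Section 6.1]{DS} applies.
\end{proof}

We record two consequences. First, the smeared fields generate a Haag--Kastler net \cite[Chapter 19]{GJ}. The log-Sobolev inequality gives $\ph(0,h)^2\le C_h(H+1)$, and the domain of $H$ is a core for $\ph(0,h)$. So $\ph(0,h)$ is a strong resolvent limit of fields smeared over shrinking time intervals. Bounded local functions of the time-zero field are therefore local operators.

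Second, an observable $O\in L^2$ in a strip $\{|t|\le\tau_0\}$ defines a form $\hat O$ by
\[
\la\Phi,e^{-\tau H}\hat Oe^{-\tau H}\Phi'\ra=\E\big[\overline{\Phi(\ph(-\tau,\cdot))}\,O\,\Phi'(\ph(\tau,\cdot))\big].
\]
By (i) the field is Markov in $t$. So (ii) implies, for $\tau$ large depending on $q$ and $\tau_0$,
\begin{equation}\label{form}
\|e^{-\tau H}\hat Oe^{-\tau H}\|\le C\sup\big\{|\E[OF]|:\ \|F\|_q\le1,\ F\text{ depends on }\{|t|\ge\tau_0\}\big\}.
\end{equation}

We say that $O$ has \emph{spin} $s$ if it transforms under rotations about $0$ like $(\partial\ph_r(0))^s$. In the reconstruction, $\partial$ and $\bar\partial$ become $-\frac i2[P_+,\cdot]$ and $\frac i2[P_-,\cdot]$, and the generator of rotations becomes the generator of boosts. Thus, if $U_\lambda$ is the boost by rapidity $\lambda$, then on vectors of bounded energy
\begin{equation}\label{boost}
U_\lambda^*\hat OU_\lambda=e^{s\lambda}\hat O .
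\end{equation}

\subsubsection{Estimates}

The proof of Lemma \ref{lem:lattice}(i) follows \cite{BD,CE}. Part (iii) uses a frequency function in the manner of \cite{Poo,KP}. Higher derivatives of tilted averages are also used in \cite{BKL}.

\begin{proof}[Proof of Lemma \ref{lem:lattice}]
(i) By FKG, (b) and the Griffiths inequalities, the entries of $\Cov X$ lie between $0$ and their values at $u=0$, $y=0$. There, a linear functional of $X$ is its average over $t\in[0,1]$ plus a functional of $\partial_t\ph$. The first is controlled by (a) and the second by (c). Hence $\Cov X\le C_0$.

Such a bound for all tilts implies that conditioning on one more unit of the process $Y$ keeps a fixed fraction of the entropy \cite{CE}. After that conditioning the law of $X$ is more log-concave than $N(0,B)$, by Pr\'ekopa's theorem. The Bakry--\'Emery criterion gives the log-Sobolev inequality.

Finally $f\cdot\nabla_y^n\la F\ra=\la F\,f\cdot{:}X^{\otimes n}{:}\ra$, with Wick products taken in the tilted measure. They have mean zero, and their gradients are Wick products of one degree less. Applying the Poincar\'e inequality $n$ times gives the last bound, for every $F\in L^2$.

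(ii) Condition on the row $t=-\tau$ with two boundary conditions at sup-distance $1$, and run the two Langevin dynamics with the same noise. The potential is convex, so the difference obeys the maximum principle. Let $\alpha=(1+2\pi u\tau)^{-1}$. The function that decreases linearly from $1$ to $\alpha$ on $[-\tau,0]$ and equals $\alpha$ for $t\ge0$ is a supersolution.

Hence the conditional expectation $K$, from functions of $\{t\ge\tau\}$ to functions of $\{t\le-\tau\}$, contracts sup-norm Lipschitz constants by $\alpha$. So does $K^*$. For Lipschitz $F$ it follows that $\Var((K^*K)^kF)\le C_F\alpha^{4k}$. The spectral theorem gives $\|K\|\le\alpha$ on centred functions.

(iii) Let $\E F^2=1$, $Z(u,y)=\la F\ra_{u,y}$, $v_n(u)=\E|\nabla^nZ(u,Y_u)|^2$ and $v=v_0$. The process $Y$ is a diffusion with drift $\la X\ra_{u,y}$, and $(\partial_u+\la X\ra\cdot\nabla+\frac12\Delta)Z=0$. Differentiate this equation, use It\^o's formula, and bound the derivatives of the drift by (i). We get $v_n\le C_n$ and
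\[
v'=v_1,\qquad v_1'=v_2-2\E[\nabla Z\cdot(\Cov X)\nabla Z],\qquad v_n'\le v_{n+1}+C_n\sum_{k\le n}v_k .
\]
Integrating $n_0+1$ times gives, for $u\le1$,
\begin{equation}\label{upper}
v(u)\le C_{n_0}\Big(\sum_{n\le n_0}v_n(0)+u^{n_0+1}\Big).
\end{equation}

If $p$ is the density of $Y_u$, then $-\nabla^2\log p=u^{-1}-\Cov X$. Let $\mathsf L=-\Delta-\nabla\log p\cdot\nabla$. By Cauchy--Schwarz and Bochner's formula,
\[
(v')^2=\E[Z\,\mathsf LZ]^2\le v\,\E[(\mathsf LZ)^2]\le v\big(v''+(u^{-1}+C_0)v'\big).
\]
So $e^{C_0u}uv'/v$ is nondecreasing. If $v(s)\ge\eps$, then $uv'/v\le N:=C_0se^{C_0s}/\eps$ on $(0,s]$, and therefore $v(u)\ge\eps(u/s)^N$. Take $n_0\ge N$ and $u$ small. Comparison with \eqref{upper} bounds $\sum_{n\le n_0}v_n(0)$ from below by a constant that depends only on $s$ and $\eps$.
\end{proof}

\subsection{Wave functions}

For a bounded local operator $A$ and $\xi=(\tau,x,\eta)$, let $A(\xi)$ be $A$ boosted by the rapidity $\eta$ and then translated by the real time $\tau$ and by $x$. Given finitely many such operators, put
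\[
\Gamma f=\sum_n\sum_{i_1,\dots,i_n}\int f_{i_1\dots i_n}(\xi_1,\dots,\xi_n)\,A_{i_1}(\xi_1)\cdots A_{i_n}(\xi_n)\Omega\;d\xi ,
\]
with finitely many $n\ge0$. The Poincar\'e group acts on each point through the generators
\[
\omega=i\partial_\tau,\qquad k=-i\partial_x,\qquad \ell=x\omega-\tau k+\sigma,\quad\text{where }\sigma=i\partial_\eta .
\]
We call $f$ a \emph{wave function} if, as a function of the variables $(\omega_i,k_i,\eta_i)$, it has compact support in $\{\omega_i>m/4\}$, and all norms $\|f\|_N=\|\la(\tau,\sigma)\ra^Nf\|_{L^2}$ are finite. No decay in $x$ is required.

Expanding in truncated vacuum expectations gives
\begin{equation}\label{gram}
\la\Gamma f,\Gamma g\ra=\sum_\pi\cG_\pi(f,g),
\end{equation}
where $\pi$ runs over the partitions of the points of $f$ and $g$ into blocks. The kernel of each block is Poincar\'e invariant. By the cluster theorem \cite{Fre} it is $O(\la\operatorname{diam}x\ra^{-N}\prod_i\la\tau_i\ra^N)$ for every $N$ and bounded $\eta_i$. A block with points on one side only contributes zero, since its total energy is positive. By Schur's test the other terms are bounded by $C\|f\|_N\|g\|_N$ for some $N$. So $\Gamma$ extends from Schwartz functions to all wave functions.

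\begin{proposition}\label{prop:wave}
For every $\Lambda$ there is a linear map $R$ from $\cH_\Lambda$ to wave functions with a fixed support, bounded in each norm $\|\cdot\|_N$, such that $\Gamma R=1$.
\end{proposition}

\begin{proof}
Call an operator on $\ell^2$ \emph{good} if it is a norm limit of operators $\Gamma L$, with each $L$ a bounded map into wave functions of fixed support. It suffices to show that $\sT$ is good. Indeed, surjectivity is an open condition, so some $E_{\Lambda+1}\Gamma L$ has a bounded right inverse. Multiplying the wave function by a smooth cutoff in $\sum\omega_i$ then removes the projection.

By continuity we may consider $\sT(\psi_1,\dots,\psi_n)$ with bounded centred $\psi_i$. For $n=1$, smear $\psi$ with an approximate identity in $\eta$ and with a cutoff in $(\omega,k)$ that equals $1$ on a large part of $\{\omega\ge m\}$. The resulting vector tends to $\psi$, with uniformly summable correlations in $x$. So $\sT(\psi)$ is the limit of the corresponding operators $\Gamma L_\psi$.

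For $n\ge2$, first restrict to configurations whose points are more than $D$ apart, and let $L=\bigotimes L_{\psi_i}$. As $D\to\infty$ only pairings survive in the Gram operator of $\sT-\Gamma L$. Its norm on these configurations is therefore at most $\sqrt{n!}\,\|\bigotimes\sT(\psi_i)-\bigotimes\Gamma L_{\psi_i}\|+o(1)$, which can be made small.

The other configurations split into finitely many sets on each of which one difference, say $x_1-x_2$, is fixed. The generating function gives
\[
{:}F_1F_2F_I{:}={:}(F_1F_2)F_I{:}-\sum_{I'\subset I}\big(\kappa(F_1,F_{I'})\,{:}F_2F_{I\setminus I'}{:}+\kappa(F_2,F_{I'})\,{:}F_1F_{I\setminus I'}{:}\big).
\]
So this part is a finite sum of operators $\sT$ with fewer factors, composed with bounded maps between $\ell^2$ spaces. It is good by induction.
\end{proof}

\section{Asymptotic completeness}

\subsection{Symbols}

Fix $\Lambda$, and take the tensor product of more than $\Lambda/m+1$ copies of the theory. We call the index of a copy its \emph{colour}. Let $\cK$ be the subspace of total energy in $[0,\Lambda)$. The original theory corresponds to colour $1$, with the vacuum in all other colours.

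Each point of a wave function now carries a colour, and \eqref{gram} holds with monochrome blocks only. The tensor power of $R$, again denoted by $R$, is a right inverse of $\Gamma$ on $\cK$.

A \emph{configuration} is a finite family of points $(\omega_i,k_i,y_i)$ with $\omega_i>m/4$ and $|k_i|<K\omega_i$. The constant $K\ge2$ is chosen so large that this covers the support of $R$. A subset $C$ of the points has energy, momentum and centre
\[
E_C=\sum_{i\in C}\omega_i,\qquad P_C=\sum_{i\in C}k_i,\qquad Y_C=E_C^{-1}\sum_{i\in C}\omega_iy_i .
\]
To \emph{merge} $C$ is to replace it by the single point $(E_C,P_C,Y_C)$. In symbols, $E$ and $P$ denote the total energy and momentum.

\begin{definition}\label{def:symbol}
A \emph{symbol} is a matrix $a(c',c)$, indexed by colourings of the points, whose entries are smooth functions of the configuration with bounded derivatives of all orders. It is invariant under relabelling, and for some $\eps>0$ the following hold.
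\begin{enumerate}
\item It vanishes for $E\ge\Lambda-\eps$.
\item Suppose that $|y_i-y_j|<\eps$. If exactly one of $c_i=c_j$ and $c'_i=c'_j$ holds, then $a(c',c)=0$. If both hold, then $a(c',c)$ is unchanged by merging $i$ and $j$.
\end{enumerate}
\end{definition}

We often leave a smooth cutoff in $E$ implicit. Symbols form a $*$-algebra. It is stable under smooth functional calculus and under the derivations
\[
\cD=\sum_i\frac{k_i}{\omega_i}\partial_{y_i},\qquad\cL=\cD-y\cdot\nabla_y .
\]

For large $r$, substitute $y_i=\ell_i/(r\omega_i)$ in $a$, cut off to small $\tau/r$ and $\sigma/r$, and let $a^w_r$ be the Weyl quantisation. This is a semiclassical operator with parameter $1/r$ and base variables $(\omega,k,\eta)$, so the standard calculus applies \cite[Chapter 4]{Zwo}. It is bounded in each $\|\cdot\|_N$. Outside any neighbourhood of $\operatorname{supp}f\cap\{E\le\Lambda-\eps\}$ the function $a_r^wf$ is $O(r^{-\infty})$, and we cut that tail off. All these cutoffs only matter up to $O(r^{-\infty})$. Define
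\[
\Op_r(a)=\Gamma a_r^wR:\cK\to\cK .
\]

\begin{lemma}\label{lem:calc}
Let $g$ be a wave function, built from any finite family of local operators, that is supported in $\{|k_i|<K\omega_i\}$ and has $\Gamma g\in\cK$. Then
\begin{equation}\label{consistent}
\Op_r(a)\Gamma g=\Gamma a_r^wg+O(r^{-2})\|g\|_N .
\end{equation}
In operator norm,
\begin{align*}
\Op_r(a)^*&=\Op_r(a^*)+O(r^{-2}),\\
\Op_r(a)\Op_r(b)&=\Op_r(ab)+O(r^{-1}),\\
i[H,\Op_r(a)]&=r^{-1}\Op_r(\cD a)+O(r^{-2}),\\
\partial_r\Op_r(a)&=-r^{-1}\Op_r(y\cdot\nabla a)+O(r^{-2}).
\end{align*}
If $a\ge0$, then $\operatorname{Re}\Op_r(a)\ge-Cr^{-\alpha}$ for some $\alpha>0$. The constants depend on a symbol only through $\eps$ and finitely many derivatives.
\end{lemma}

\begin{proof}
The main point is the identity
\begin{equation}\label{sym}
\la\Gamma f,\Gamma a_r^wg\ra=\la\Gamma(a^*)_r^wf,\Gamma g\ra+O(r^{-2})\|f\|_N\|g\|_N .
\end{equation}

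Fix a partition $\pi$ in \eqref{gram}, with blocks $\beta$. The form $\cG_\pi$ is $O(r^{-\infty})$ on functions supported where some block has diameter at least $\eps r/4$. Elsewhere $a$ vanishes unless the blocks are monochrome both before and after the recolouring. It then equals its value $a_\pi$ on the configuration with every block merged. The same function, conjugated, appears when $a^*$ acts on $f$. So it suffices to compare $\cG_\pi(f,a_\pi^wg)$ with $\cG_\pi(\bar a_\pi^wf,g)$, where $a_\pi$ is a scalar function of the variables $(E_\beta,P_\beta,Y_\beta)$.

Split $a_\pi$ by a partition of unity in the $Y_\beta$ into pieces supported near integer points $(n_\beta)$. In each piece we may cut $f$ and $g$ off to $|x_i/r-n_\beta|\le C$ for $i\in\beta$. By pseudolocality and the decay of the kernel, the error is $O(r^{-\infty})$ times the norms of $f$ and $g$ weighted by $\prod_i\la x_i/r-n_\beta\ra^{-2}$. These local norms are square summable over the cells. It is therefore enough to treat one cell. Translating each block separately, we may take $n_\beta=0$.

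Now $a_\pi$ is a compactly supported function of $E_\beta$, $P_\beta$ and $r^{-1}\sum_{i\in\beta}\ell_i$. By Fourier inversion we may replace it by $e^{iJ}$, with $J$ a real linear combination of these generators, provided the errors grow polynomially in the coefficients. Poincar\'e invariance of each block gives exactly
\[
\cG_\pi(f,J^wg)=\cG_\pi(J^wf,g).
\]
The functions $f$ and $g$ are microlocalised in a compact set, so we may cut $J$ off outside it. The Poisson bracket of $J$ and $e^{isJ}$ vanishes, and hence $(Je^{isJ})^w=J^w(e^{isJ})^w+O(r^{-2})$. Thus the $s$-derivative of $\cG_\pi((e^{-i(1-s)J})^wf,(e^{isJ})^wg)$ is $O(r^{-2})$. Integration over $s\in[0,1]$ proves \eqref{sym}.

Apply \eqref{sym} to $g-R\Gamma g$, which $\Gamma$ annihilates, and to $f=R\Psi$ with arbitrary $\Psi\in\cK$. This gives \eqref{consistent}. The four identities then follow from the Weyl calculus, since $H\Gamma=\Gamma\sum\omega_i$ and $i[\omega,\ell]=k$. For $a\ge0$, quantise $\sqrt{a+\delta}$ times an energy cutoff. This gives the lower bound $-C\delta-C\delta^{-C}r^{-1}$, and we choose $\delta$ to be a small negative power of $r$.
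\end{proof}

\subsection{A convex function}

Consider configurations with $E\le\Lambda$. For a partition $\cC$ of the points into clusters, put
\[
g_\cC=\sum_{C\in\cC}E_CY_C^2-|\cC|=\sum_i\omega_iy_i^2-\sum_{C\in\cC}\sum_{i\in C}\omega_i(y_i-Y_C)^2-|\cC| .
\]

\begin{lemma}\label{lem:gap}
There are $\delta\in(0,\frac12)$ and $\eps,C_1>0$ with the following property. If $g_\cC\ge\max_{\cC'}g_{\cC'}-\delta$, then the clusters of $\cC$ have diameter at most $C_1$ and mutual distance at least $\eps$.
\end{lemma}

\begin{proof}
There are at most $4\Lambda/m$ points, and comparison with the partition into singletons bounds the diameters. Joining two clusters changes $g_\cC$ by $1-\frac{E_CE_{C'}}{E_C+E_{C'}}(Y_C-Y_{C'})^2$. Hence $(Y_C-Y_{C'})^2\ge2/\Lambda$.

Suppose that $i\in C$, $j\in C'$ and $|y_i-y_j|<\eps$. We may assume that $d=|y_i-Y_C|\ge|y_j-Y_{C'}|$, so that $d\ge(2\Lambda)^{-1/2}-\eps$. Moving $i$ to $C'$ increases $g_\cC$ by
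\[
\frac{\omega_iE_C}{E_C-\omega_i}d^2-\frac{\omega_iE_{C'}}{E_{C'}+\omega_i}(y_i-Y_{C'})^2\ge\omega_i\Big(\big(1+\tfrac m{4\Lambda}\big)d^2-(d+\eps)^2\Big).
\]
This exceeds $\delta$ when $\eps$ and $\delta$ are small, which is a contradiction.
\end{proof}

Let $h$ be smooth and convex, zero on $(-\infty,-\delta]$ and strictly increasing afterwards, with $h(0)=1$. Define a smoothed maximum $G$ by
\[
\sum_\cC h(g_\cC-G)=1 .
\]
It is a smooth convex function of the numbers $g_\cC$, and $G\ge\max g_\cC$. The weights $q_\cC=\partial G/\partial g_\cC$ are nonnegative and sum to one.

We call $\cC$ \emph{active} if $q_\cC>0$. Then $g_\cC>G-\delta$, so Lemma \ref{lem:gap} applies to $\cC$. Hence $G$ and the weights are unchanged by merging points at distance less than $\eps$, and $q_\cC$ and $G-\sum\omega_iy_i^2$ have bounded derivatives. By convexity, the Hessian of $G$ in $y$ dominates $\sum q_\cC\operatorname{Hess}g_\cC$. The versions \emph{at resolution} $\rho$ are $G_\rho(y)=\rho^2G(y/\rho)$ and $q_\cC(y/\rho)$.

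We need two symbols that change colours.
\begin{itemize}
\item The \emph{splitting} symbol $J$ acts on the points of one colour, and requires a second colour to be absent. It gives the second colour to a proper subset $C$ with amplitude $\sum_{\cC\ni C}q_\cC$. We have $J^*J\ge c>0$ when those points have diameter larger than $C_1\rho$.
\item The \emph{joining} symbol $\beta$ gives colour $1$ to all points. Its amplitude is the sum of $q_\cC$ over partitions into monochrome clusters. This equals one when points of different colours are more than $C_1\rho$ apart.
\end{itemize}

\subsection{Asymptotic observables}

We write $\Phi_t=e^{-itH}\Phi$.

\begin{proposition}\label{prop:limit}
For every symbol $a$, the strong limit $a^+=\lim_{t\to\infty}e^{itH}\Op_t(a)e^{-itH}$ exists. The map $a\mapsto a^+$ is a $*$-homomorphism that preserves positivity, and $a^+$ commutes with $H$ and $P$.
\end{proposition}

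\begin{proof}
By Lemma \ref{lem:calc}, the Heisenberg derivative of $\Op_t(a)$ is $t^{-1}\Op_t(\cL a)+O(t^{-2})$ when $a$ has bounded support in $y$. Let $a$ be such a symbol, and self-adjoint. Put $w_i=k_i/\omega_i-y_i$. Then $\cL a=w\cdot\nabla a$ and $\cL(1+\cL)a=\operatorname{Hess}a(w,w)$.

In this proof $G$ denotes the sum over colours of $G_\rho$ applied to the points of that colour. We choose $\rho$ so that active clusters have diameter less than the constant $\eps$ of $a$. Then
\[
\cL(1+\cL)G\ge2W,\qquad W=\sum_{\rm colours}\sum_\cC q_\cC\sum_{C\in\cC}E_C\Big(\frac{P_C}{E_C}-Y_C\Big)^2 .
\]
Locally, each entry $a(c',c)$ depends only on the merged clusters of any active partition, for either of the two colourings. Hence, as matrices,
\begin{equation}\label{dom}
\pm\cL(1+\cL)a\le CW,\qquad(\cL a)^2\le CW .
\end{equation}

From $\cL(E_CY_C^2)\le K^2E_C-E_CY_C^2$ we get $\cL G\le K^2\Lambda-G$. Let $\chi$ be nonincreasing and eventually zero, with $\chi(G)=1$ on $\{G\le K^2\Lambda\}$ and on the support of $a$. Then $\cL\chi(G)\ge0$, and for a large constant $C$,
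\[
\cL\big[\chi(G)(G+\cL G+C)\big]\ge2\chi(G)W .
\]
The bracket is a bounded symbol. For a suitable $C'$ the operators $Z_t=\operatorname{Re}\Op_t(\chi(G)W)+C't^{-\alpha}$ are therefore nonnegative and satisfy
\[
\int_1^\infty\la\Phi_t,Z_t\Phi_t\ra\,\frac{dt}t\le C\|\Phi\|^2 .
\]

By \eqref{dom}, the matrix elements of the Heisenberg derivative of $\Op_t(a+\cL a)$ are at most $Ct^{-1}\|Z_t^{1/2}\Psi_t\|\|Z_t^{1/2}\Phi_t\|$. By Cauchy--Schwarz the strong limit exists for $a+\cL a$. Also $\|\Op_t(\cL a)\Phi_t\|^2$ is integrable against $dt/t$ and has derivative $O(1/t)$, so it tends to zero. Thus $a^+$ exists.

To remove the support condition, let $\Phi$ have energy at most $\Lambda'<\Lambda$. The function $\operatorname{Re}\la\Phi_t,\Op_{t+t_0}(\chi(G))\Phi_t\ra$ has derivative at least $-C(t+t_0)^{-1-\alpha}$. Its value at $t=0$ tends to $\|\Phi\|^2$ as $t_0\to\infty$. Hence $\Op_t(1-\chi(G))\Phi_t\to0$, and we may replace any symbol $a$ by $a\chi(G)$. The remaining claims follow from Lemma \ref{lem:calc}, since smooth functions of $(E,P)$ are central symbols.
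\end{proof}

\subsection{States that remain a single cluster}

Let $\cH^{\rm s}$ be the space of vectors $\Phi\perp\Omega$ in $\cH$, of energy less than $\Lambda$, such that $a^+\Phi=0$ for every one-colour symbol $a$ that vanishes on configurations with at most one point.

\begin{proposition}\label{prop:single}
The space $\cH^{\rm s}$ is the part of $\cH_{\rm pp}$ of energy less than $\Lambda$. Moreover, the spectral claims of Theorem \ref{thm:AC} hold.
\end{proposition}

Let $b$ be the weight of the partition with one cluster, with $b=0$ on the empty configuration. Put $K_r=\Op_r(b)$, and let $\Pi_c$ be the projection onto the continuous subspace of $M$. We use the following compactness statement, proved below.

\begin{lemma}\label{lem:rage}
Fix $r$. The average of $e^{itH}\Pi_cK_rK_r^*\Pi_ce^{-itH}$ over $[0,T]$ tends to zero in norm as $T\to\infty$. If $e_j\in\fh$ are orthonormal eigenvectors of $M$ and $\Phi_j=h(P)e_j$, then $\sup_t\|K_r^*\Phi_{j,t}\|\to0$ as $j\to\infty$.
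\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:single}]
Let $\psi$ have mass $M_0$, and put $\omega_0(k)=(k^2+M_0^2)^{1/2}$. By cyclicity we can approximate $\psi$ by $\Gamma f$, with $f$ a one-point wave function. Then $\Gamma(e^{-it\omega_0(k)}f)$ approximates $\psi_t$ uniformly in $t$, and these wave functions have constant norms. By \eqref{consistent}, $\psi\in\cH^{\rm s}$.

For the converse, let $\Phi\in\cH^{\rm s}$ be a unit vector of energy at most $\Lambda'<\Lambda$. Write $\la A\ra_T$ for the average of $\operatorname{Re}\la\Phi_t,A\Phi_t\ra$ over $[T,2T]$. All scales, and $T$, are powers of two.

\emph{Step 1.} Consider the symbol
\[
p=\cD^2G-\frac{2P^2}E\ \ge\ 2\sum_\cC q_\cC\Big(\sum_{C\in\cC}\frac{P_C^2}{E_C}-\frac{P^2}E\Big)\ \ge\ 0 .
\]
It vanishes on one-point configurations, so $\la\Op_{\delta T}(p)\ra_T\to0$ for each fixed $\delta$. The function $\cD(G-G_2)$ is a bounded symbol, and
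\[
i[H,r\Op_r(\cD(G-G_2))]=\Op_r(p)-\Op_{2r}(p)+O(r^{-1}).
\]
Average this in time and sum over the scales between $r$ and $\delta T$. The total error is $O(\delta+r^{-1})$. Hence
\begin{equation}\label{pressure}
\limsup_{T\to\infty}\la\Op_r(p)\ra_T\le C/r .
\end{equation}

\emph{Step 2.} Suppose that the mass spectrum of $\Phi$ lies in a compact set $\Delta$ disjoint from the closed set $\mathcal T$. Let $\zeta(E,P)$ be a cutoff equal to one on the spectrum of $\Phi$, supported where the mass is near $\Delta$. Let $g(E,P)\in[0,1]$ vanish where the mass is very near $\overline\Sigma$, and equal one outside a slightly larger neighbourhood.

The difference $\sum P_C^2/E_C-P^2/E$ vanishes only if the clusters have equal velocities, and then their masses add. So, if the neighbourhoods are small, it is bounded below on $\operatorname{supp}\zeta$ whenever $|\cC|\ge2$ and no cluster has $g(E_C,P_C)=1$.

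Choose scales $r_1\ll r_1'\ll r_2\ll\dots\ll r_n'$. Below, a subscript on a symbol indicates its scale. Suppose that a configuration has no pair distance in $[\eps r_j,C_1r_j']$. By Lemma \ref{lem:gap} it then has a unique active partition, the same at both scales, whose clusters have diameter less than $\eps r_j$. In that case
\[
\zeta^2\le Cp_{r_j}+b_{r_j}^2+J_{r_j'}^*\,(g^2b_{r_j}^2)^{(2)}\,J_{r_j'},
\]
where the superscript means that the symbol acts on colour $2$. The right side is always nonnegative, and the condition fails for at most $(4\Lambda/m)^2$ values of $j$. For large $n$, the average of the right side over $j$ is thus at least $\frac34\zeta^2$ everywhere.

We quantise this inequality at scale $r_1$. The error is $O(r_1^{-\alpha})$, uniformly in the larger scales. The first term is handled by \eqref{pressure}. The last term becomes
\[
\Op_{r_j'}(J)^*\,\big(1\otimes gK_{r_j}K_{r_j}^*g\big)\,\Op_{r_j'}(J),\qquad g=g(H,P).
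\]
The operator $g$ annihilates $\cH_{\rm pp}$, and $[H,\Op_{r'_j}(J)]=O(1/r_j')$. By Lemma \ref{lem:rage}, the time average of this term is small once $r_j'$ is large in terms of $r_j$. We conclude that, with scales independent of $\Phi$,
\begin{equation}\label{tight}
\limsup_{T\to\infty}\frac1n\sum_j\la K_{r_j}K_{r_j}^*\ra_T\ge\frac12 .
\end{equation}

\emph{Step 3.} The space $\cH^{\rm s}$ is invariant under $\Pi_c$. By \eqref{tight} and Lemma \ref{lem:rage}, it has no continuous mass spectrum in $\Delta$. Taking $\Lambda$ large, we see in the same way that $\Delta$ contains only finitely many eigenvalues, counted with multiplicity.

Hence $\overline\Sigma\subset\Sigma\cup\mathcal T$. The set $\mathcal T\cap[0,E+m]$ is countable if $\overline\Sigma\cap[0,E]$ is. By induction, $\overline\Sigma$ and $\mathcal T$ are countable. So $\mathcal T$ carries no continuous spectrum either.
\end{proof}

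\begin{proof}[Proof of Lemma \ref{lem:rage}]
The functions in the range of $b_r^wR$ are square integrable in $x_1$ and of Schwartz class in the remaining variables $(\tau_i,\eta_i,x_i-x_1)$. Expand them in Hermite functions of the latter, and reapply the support cutoff. This writes $K_r$ as a norm convergent sum $\sum_jT_{\psi_j}L_j$, where the $L_j$ are bounded and
\[
T_\psi f=\int f(x)e^{-ixP}\psi\,dx .
\]
Each $\psi_j$ is the image under $\Gamma$ of a smooth compactly supported wave function. So it is orthogonal to $\Omega$, has bounded energy, and lies in the domain of the boost generator. In the representation $L^2(dP;\fh)$ it is therefore a continuous function $\psi_j(P)$ of compact support.

It suffices to treat $T_\psi T_\psi^*$, which is multiplication by $2\pi|\psi(P)\ra\la\psi(P)|$. The first claim follows from Wiener's theorem, uniformly in $P$ because the range of $\psi(\cdot)$ is compact. The second follows from $\la\psi(P),e_j\ra\to0$.
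\end{proof}

\subsection{Wave operators: proof of Theorem \ref{thm:AC}}\label{sec:HR}

Let $M_1,\dots,M_n\in\Sigma$ and $\epsilon_j(k)=(k^2+M_j^2)^{1/2}$. Let $f$ be a smooth $n$-point wave function on whose support the velocities $\epsilon_j'(k_j)$ are distinct. We write $\Gamma_\otimes f$ for its image when the points have distinct colours, and $\psi$ for the projection of $\Gamma_\otimes f$ onto the masses $M_j$. Such vectors $\psi$ are total in $\cH_{\rm pp}^{\otimes n}$.

Cut $f$ off smoothly to $|\omega_j-\epsilon_j(k_j)|\le\delta$ and call the result $f^\delta$. Put $f_t=e^{-it\sum\epsilon_j(k_j)}f$. Then $\|\Gamma_\otimes f_t^\delta-\psi_t\|$ does not depend on $t$ and tends to zero with $\delta$. The outgoing state is defined by
\begin{equation}\label{HR}
\lim_{\delta\to0}\limsup_{t\to\infty}\|e^{itH}\Gamma f_t^\delta-\psi^{\rm out}\|=0,
\end{equation}
and $\Wout$ maps the Fock vector with factors $\psi$ to $\psi^{\rm out}$. For isolated shells the limit in $\delta$ is unnecessary.

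To see that $\psi^{\rm out}$ exists, take $\Lambda$ large. The action of a semiclassical operator on an oscillating function, together with \eqref{consistent}, gives
\begin{equation}\label{wkb}
\Op_t(a)\Gamma_\otimes f_t^\delta=\Gamma(\tilde af^\delta)_t+O(t^{-1}),\qquad\tilde a=a\big|_{y_j=\epsilon_j'(k_j)} .
\end{equation}
For the joining symbol at a fine resolution, this proves \eqref{HR} with $\psi^{\rm out}=\beta^+\psi$.

In \eqref{gram}, a block with two points of $f_t$ contributes $O(t^{-\infty})$, so only pairings remain. Hence $\la\psi^{\rm out},\psi'^{\,\rm out}\ra=\sum_\pi\la\psi,\pi\psi'\ra$, with the sum over permutations. So $\Wout$ is an isometry. By \eqref{wkb}, its range contains the colour $1$ component of every vector $a^+\psi$.

It remains to show that the vectors $a^+\psi$, with $\psi\in\cK\cap\bigotimes(\mathbb C\Omega\oplus\cH_{\rm pp})$, are total in $\cK$. Their orthogonal complement is invariant under all $a^+$, and hence under the projections that specify which colours are occupied. Suppose that it is nonzero. Choose in it a vector $\Psi\ne0$ with a definite set of occupied colours, of maximal size.

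At most $\Lambda/m$ colours are occupied, so one is free. Splitting any occupied colour into the free one gives $J^+\Psi=0$, by maximality. A symbol $a$ of that colour which vanishes on configurations with at most one point satisfies $a^*a\le CJ^*J$ at a fine resolution. Thus $a^+\Psi=0$. By Proposition \ref{prop:single}, every occupied factor of $\Psi$ lies in $\cH_{\rm pp}$, which is a contradiction. The limit $t\to-\infty$ is treated in the same way. \qed

\section{The conserved charge}

\subsection{An estimate for observables with spin}

Let $D_r$ be the disc of radius $r$ about $0$. We describe the field on $\partial D_r$ by its mean $c$ and its Fourier coefficients $\phi=(\phi_n)_{n\ge1}$. Let $\E_r^0$ be the expectation for the GFF in $D_r$ with these boundary values. Under the law $\mathsf P$, the $\phi_n$ are independent complex Gaussians with variances $1/(2n)$. Put
\[
\mathsf m=r^{\gamma Q}e^{\gamma|c|},\qquad\zeta(p)=p\gamma Q-\tfrac12p^2\gamma^2 .
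\]
Thus $\mathsf m$ is the typical size of $\cM(D_r)$. We have $\zeta(1)=2$, and $\zeta(p)>2$ for $1<p<4/\gamma^2$.

\begin{lemma}\label{lem:spin}
Let $p,\eps>0$ and $s\in\Z$. There are $r_0,q,C$ such that the following holds for $d\le1$ and $r\le r_0d$. Let $O$ be an observable in $D_r$ of spin $s$, made of polynomials and exponentials of the smeared field, with $\|O\|_2$ bounded by a fixed power of $1/r$. Suppose that $g=\E_r^0[Oe^{-\cM(D_r)}]$ satisfies $\|g(c,\cdot)\|_{L^2(\mathsf P)}\le\mathsf m^p$ for all $c$. Then for every $F$ depending on the field outside $D_d$,
\[
|\E[OF]|\le C(r/d)^{|s|}\,r^{\zeta(p)-\eps}\,\|F\|_q .
\]
If $g$ is a sum of multiples of such functions of spin $s$, the bounds add.
\end{lemma}

\begin{proof}
We use the radial dynamics of the GFF, as in \cite{GKRV}. In the time $t=\log(1/|z|)$, the mean $c$ is a Brownian motion and $\phi_n$ is an Ornstein--Uhlenbeck process of rate $n$. On functions of spin $s$ in $L^2(e^{-2\lambda c}dc\otimes\mathsf P)$, this semigroup has norm at most $e^{(\lambda^2/2-|s|)t}$.

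The same bound holds for the propagator $\mathsf U$ that includes the weight $e^{-\cM}$ of the annulus. Indeed, approximate $\cM$ by its conditional expectation given finitely many modes, and then by a Riemann sum in $t$. This only inserts rotation invariant multipliers with values in $[0,1]$. We propagate $g1_{\pm c>0}$ from radius $r$ to radius $r_0d$, with $\pm\lambda$ slightly larger than $p\gamma$.

Work in finite volume, and let $\E'$ refer to the model with the interaction removed from $D_d$. Then
\[
|\E[OF]|\le\|F\|_\infty\,\frac{\E'|\mathsf Ug|}{\E'e^{-\cM(D_d)}} .
\]
Given the data $(c',\phi')$ on $\partial D_d$, the data on $\partial D_{r_0d}$ are Gaussian under $\E'$. By Mehler's formula, their density has norm at most $C\exp(\lambda c'+C\sum nr_0^{2n}|\phi_n'|^2)$ in $L^2(e^{2\lambda c}dc\otimes\mathsf P)$.

Let $c_*$ be the mean on the unit circle. By the Griffiths inequalities, $\E'\cosh(Kc_*)$ is at most its value when the interaction is kept only in $D_2\setminus D_1$. That value is bounded uniformly in $L$ for every $K$. To see this, condition on $c_*$: the negative moments of GMC make the mean weight decay faster than any exponential of $|c_*|$, and it is bounded below for $|c_*|\le1$.

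By (c), convex functions of $\ph-c_*$ have at most their GFF expectation, and under the GFF $c'-c_*$ has variance $\log(1/d)$. It follows that $\cM(D_d)$ is tight under $\E'$, so the denominator is bounded below. By H\"older's inequality, the norm of the density has expectation at most $Cd^{-\lambda^2/2-\eps/4}$ if $r_0$ is small.

Multiplying the bounds proves the claim with $\|F\|_\infty$ and $\eps/2$, uniformly in $L$. This is an $L^1$ bound for the conditional expectation of $O$. Interpolating it with the $L^2$ bound gives the claim for large $q$.
\end{proof}

\subsection{Conserved currents}\label{sec:currents}

Write $j=\partial\ph$. Let $\mathcal P$ be a polynomial in $j,\partial j,\dots$ of spin $s$, and let $\alpha\in\{0,\pm\gamma\}$. The field $O=\mathcal PV_\alpha$ is regularised as
\[
O_r=\mathcal P(\partial\ph_r,\partial^2\ph_r,\dots)\,r^{\alpha^2/2}e^{\alpha\ph_r}.
\]
The Green function of the unit disc is $-\log|z-w|+\log|1-z\bar w|$. By rotation invariance, its first term gives no contraction at coinciding points that involves a derivative. Its second term is harmonic and is annihilated by $\partial_z\partial_w$. So the free expectation $\la O(z)\ra$ of $O_r(z)$ in a disc does not depend on $r$. It obeys the formal rule $\partial V_\alpha=\alpha jV_\alpha$, and it is holomorphic when $\alpha=0$.

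Fix $1<p<\min(2,2/\gamma^2)$, so that GMC has moments of order larger than $2p$. This is where we use $\gamma<\sqrt2$.

For $r'\in[r/2,r]$ the difference $O_r-O_{r'}$ has free expectation zero. So in Lemma \ref{lem:spin} we may replace $e^{-\cM}$ by $e^{-\cM}-1$, whose modulus is at most $\min(\cM,\cM^{p-1})$. By scaling, $g=O(r^{-s}\mathsf m)$ for $\alpha=0$, and $g=O(r^{-s-2}\mathsf m^p)$ for $\alpha=\pm\gamma$. Hence
\begin{equation}\label{cauchy}
|\E[(O_r-O_{r'})F]|\le Cd^{-s}\|F\|_q\times\begin{cases}r^{2-\eps},&\alpha=0,\\ r^{\zeta(p)-2-\eps},&\alpha=\pm\gamma .\end{cases}
\end{equation}
So $O=\lim O_r$ exists in correlation functions and, by \eqref{form}, as a form $\hat O$. Cumulants with one insertion of $O$ still decay exponentially in the spatial diameter $D$, as one sees by taking $r=e^{-\eps D}$.

\begin{proposition}\label{prop:cons}
Let $T_2=j^2$ and $T_4=j^4+(Q^2+1)(\partial j)^2$. For $s=2,4$ there is a field $\Theta_s=\sum_\pm\mathcal P_\pm V_{\pm\gamma}$ of spin $s-2$ such that $\bar\partial T_s=\partial\Theta_s$ away from other insertions.
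\end{proposition}

\begin{proof}
We first compute the term of first order in $\cM$, in the unit disc and with $T_s$ regularised at a small scale $\varrho$. Let $b=\alpha/2=\pm\gamma/2$.

By the Cameron--Martin formula, an insertion of $V_\alpha(w)$ shifts $j(z)$ by a mollification of $-b/(z-w)$, plus a regular part. The free expectation of $T_{s,\varrho}(z)V_\alpha(w)$ is thus a sum of terms
\[
\varrho^{-k}S\big((z-w)/\varrho\big)\,\la\mathcal P_k(z)V_\alpha(w)\ra .
\]
Here $S$ is smooth, rotates like $y^{-k}$, and equals $y^{-k}$ for $|y|\ge1$. The second factor contains only regular contractions, and is smooth and holomorphic in $z$.

Apply $\bar\partial_z$, integrate over $w$, and expand the second factor in a Taylor series. Rotation invariance and Stokes' formula give, for $k\ge1$,
\[
\frac\pi{(k-1)!}(-\partial_w)^{k-1}\la\mathcal P_k(z)V_\alpha(w)\ra\Big|_{w=z}+O(\varrho).
\]
Up to a total derivative we may replace $-\partial_w$ by $\partial_z$. The sum of these terms is then $\pi$ times the residue at $z=w$ of $T_s(j(z)-\frac b{z-w})V_\alpha(w)$.

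For $s=2$ the residue is $-2bjV_\alpha=-\partial V_\alpha$. For $s=4$ it is
\[
\big(-4bj^3+12b^2j\,\partial j+2b(Q^2+1-b^2)\partial^2j\big)V_\alpha=\partial\Big[\big(-2j^2+(6b+\tfrac2b)\partial j\big)V_\alpha\Big],
\]
because $Q^2+1-b^2=3+b^{-2}$. So there is a field $\Theta_s$ of the stated form, proportional to $\mu'$, such that
\[
\E^0_1[\bar\partial T_{s,\varrho}\,\cM(D_1)]+\E^0_1[\partial\Theta_{s,\varrho}]=O(\varrho).
\]

Now apply Lemma \ref{lem:spin} in $D_r$ to $O=\bar\partial T_{s,\varrho r}-\partial\Theta_{s,\varrho r}$, which has spin $s-1$. The free expectation of $\bar\partial T_s$ vanishes. We use $|e^{-\cM}-1+\cM|\le\cM^p$ in the first term of $O$, and $|e^{-\cM}-1|\le\cM^{p-1}$ in the second. By scaling,
\[
g=r^{-s-1}\big(O(\varrho\,\mathsf m)+O(\varrho^{-C}\mathsf m^p)\big)\quad\text{in }L^2(\mathsf P).
\]
Therefore $|\E[OF]|\le C_d(\varrho r^{-\eps}+\varrho^{-C}r^{\zeta(p)-2-\eps})\|F\|_q$. Let $\varrho$ be a small power of $r$, and take $\eps$ smaller still. The bound tends to zero with $r$.
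\end{proof}

We subtract from $\Theta_2$ its mean. The other three fields are centred because they have nonzero spin. In terms of forms the conservation law reads
\begin{equation}\label{cons}
[P_-,\hat T_s]+[P_+,\hat\Theta_s]=0,\qquad\text{that is,}\qquad[H,\hat T_s+\hat\Theta_s]=[P,\hat T_s-\hat\Theta_s].
\end{equation}

\subsection{Charges}

Fix a Schwartz function $g$ whose Fourier transform equals one near $0$ and is supported in $(-m/2,m/2)$. For a centred field $O$ as above, put
\[
O(\chi)=\iint g(t)\chi(x)\,e^{itH-ixP}\hat Oe^{-itH+ixP}\,dt\,dx .
\]
Let $\chi_L=\chi(\cdot/L)$, where $\chi$ is the square of an even real test function and $\chi(0)=1$.

\begin{lemma}\label{lem:charge}
We have $\|E_\Lambda O(f)E_\Lambda\|\le C_\Lambda\|f\|_\infty$, and $E_\Lambda O(\chi_L)E_\Lambda$ converges weakly as $L\to\infty$. The charges $I_{s-1}=\lim_L(T_s+\Theta_s)(\chi_L)$ commute with $H$ and $P$. Under both wave operators they become the second quantisation of their restriction to $\cH_{\rm pp}$.
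\end{lemma}

\begin{proof}
By Proposition \ref{prop:poly}, each $\Phi\in\cH_\Lambda$ equals $u(H)\sT f$ with $\|f\|\le C\|\Phi\|$, for a fixed $u\in C_c^\infty$. The operator $u(H)$ is an integral of $e^{-\tau H}$ along a vertical line in the complex plane, with a Schwartz weight.

For large real $\tau,\tau'$ the quantity $\la\sT f,e^{-\tau H}\hat O(x)e^{-\tau'H}\sT f'\ra$ is a Euclidean expectation, which we expand in cumulants. Each cumulant is $O(e^{-cD})$ in its spatial diameter $D$. By \eqref{form} it extends to a bounded analytic function on a product of half-planes. The two-constants theorem gives the bound $O(e^{-cD/(|\tau||\tau'|)})$ at distance one from their boundaries. So the decay in $D$ stays rapid, with constants polynomial in $|\tau|$ and $|\tau'|$.

Blocks without $O$ depend only on $\tau+\tau'$. The integral against $g(t)$ therefore acts only on the block that contains $O$. By the mass gap it annihilates that block unless the block has points on both sides. Schur's test now gives the norm bound. For finitely supported $f,f'$ the integral over $x$ converges absolutely, which gives weak convergence. By \eqref{cons}, the commutators with $H$ and $P$ involve $\chi_L'$ and so vanish in the limit.

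For the last claim, consider the vectors
\[
\Psi(t)=\int f_t(x)\,\psi_1(x_1)\cdots\psi_n(x_n)\Omega\,dx ,
\]
where the $\psi_i$ are bounded centred local functions of the time-zero field and $f_t$ is a wave packet with distinct velocities. Let $\Psi_\otimes(t)$ be the tensor product version. As $t\to\pm\infty$ only pairings survive in the expansion, with $O$ attached to one pair. Writing $I$ for the charge, we get
\[
\la\Psi(t),u(H)^2I\Psi'(t)\ra=\sum_\pi\la\Psi_\otimes(t),u(H)^2\,d\Gamma(I)\,\pi\Psi_\otimes'(t)\ra+o(1).
\]
The $\psi_i$ can be chosen so that $\Psi_\otimes(0)$ is close to a given product $\psi$ of one-particle states. By the pairing formula of Section \ref{sec:HR}, $e^{itH}\Psi(t)$ is then eventually close to $\psi^{\rm out}$, or to $\psi^{\rm in}$. Since $u(H)^2I$ is bounded, the claim follows.
\end{proof}

\begin{lemma}\label{lem:ward}
We have $I_1=\pi P_+$.
\end{lemma}

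\begin{proof}
Let $F$ and $F'$ be products of fields at distinct points far in the future, and let $z_i$ be the points of $F$. Such vectors are total. For a test function $\chi$ on the plane, put $\mathcal J(\chi)=\int(\bar\partial\chi\,T_2-\partial\chi\,\Theta_2)\,d^2z$.

By Proposition \ref{prop:cons}, $\E[\overline{\vartheta F'}\mathcal J(\chi)F]$ is the same for all $\chi$ that equal one near the $z_i$ and vanish near the points of $\vartheta F'$. Let $\chi$ tend to the indicator of $\{t>0\}$. By exponential decay, this value is $-\frac i2$ times the integral of $T_2+\Theta_2$ over $\{t=0\}$, inserted between $[F']$ and $[F]$.

Next let $\chi$ be a sum of bumps of radius $d$ about the $z_i$, and regularise all fields at a scale $r$ equal to a small multiple of $d$. By \eqref{cauchy} this costs $o(1)$ as $d\to0$, and the term with $\Theta_2$ is $O(d^{1-\eps})$. What remains is $-\frac12\int\chi\,\partial\ph_r\,\Delta\ph_r$, to which we apply Gaussian integration by parts.

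The contraction of $\Delta\ph_r$ with $\partial\ph_r$ vanishes by rotation invariance. The contraction with the interaction is $O(d^2r^{-1-\eps})$. The contractions with $F$ tend to $\pi\sum_i\partial_{z_i}F$, which is the vector $-\frac{i\pi}2P_+[F]$.

The resulting identity holds for all Euclidean time translates of $F$ and $F'$. As in the previous proof it extends to complex times, and hence to the vectors $u(H)[F]$ and $u(H)[F']$.
\end{proof}

For a vector $\Phi$ of bounded energy, we define the densities on a light ray by
\[
\mathsf t_s(y)=\la\Phi,e^{-iyP_+/2}\,\hat T_s\,e^{iyP_+/2}\Phi\ra .
\]
They are bounded functions of $y$.

\begin{lemma}\label{lem:shell}
On each mass shell we have $I_{s-1}=c_{s-1}P_+^{s-1}$, with $c_{s-1}$ bounded and independent of $\theta$. Let $\Phi=h(\theta)e$, where $e$ is an eigenvector of $M$ and $h\in C_c^\infty(\R\setminus\{0\})$ is real. Then $\la\Phi,I_{s-1}\Phi\ra=\lim_L\int\chi_L\mathsf t_s$.
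\end{lemma}

\begin{proof}
Let $O$ be centred and of spin $s'$. By \eqref{boost}, the form $\hat O$ restricted to the vectors $h(\theta)e$ has a kernel $e^{s'(\theta+\theta')/2}k_O(\theta-\theta')$. The form is bounded on bounded energies, so near $0$ the distribution $k_O$ has bounded Fourier transform. Put
\[
N_O(L)=\int k_O(v)\,L\hat\chi\big(2L\sinh\tfrac v2\big)\,dv ,
\]
with a fixed cutoff to small $v$.

Let $\Pi$ be $P$ or $P_+/2$, and let $w(\theta)=\Pi'(\theta)$. In both cases $\Pi(\theta+\frac v2)-\Pi(\theta-\frac v2)=2w(\theta)\sinh\frac v2$. Since $h(\theta+\frac v2)h(\theta-\frac v2)=h(\theta)^2+O(v^2)$, we obtain
\begin{equation}\label{N}
\int\chi_L(y)\la\Phi,e^{-iy\Pi}\hat Oe^{iy\Pi}\Phi\ra\,dy=\int\frac{h(\theta)^2e^{s'\theta}}{w(\theta)}N_O(Lw(\theta))\,d\theta+O(L^{-1}).
\end{equation}
Smearing with $g(t)$ does not affect this, because it leaves the kernel unchanged near $v=0$.

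For $\Pi=P$ the left side converges for every $h$, by Lemma \ref{lem:charge}. So $\lambda\mapsto N_O(Le^\lambda)$ converges as a distribution. The limit is translation invariant, hence a constant $n_O$.

By \eqref{cons}, $k_{T_s}-k_{\Theta_s}$ is a multiple of $\delta_0$. The multiple is zero, since otherwise $N_{T_s}-N_{\Theta_s}$ would grow like $L$. Now \eqref{N} gives
\[
\la\Phi,I_{s-1}\Phi\ra=n_{T_s}\int h^2\,\frac{e^{s\theta}+e^{(s-2)\theta}}{M\cosh\theta}\,d\theta=\frac{2n_{T_s}}M\int h^2e^{(s-1)\theta}d\theta=\lim_L\int\chi_L\mathsf t_s .
\]
The charge commutes with $P$, so on the shell it acts by multiplication in $\theta$. The first claim follows by polarisation in $e$.
\end{proof}

\subsection{Positivity: proof of Theorem \ref{thm:charge}}

The next lemma is an averaged null energy condition of higher spin, of the kind proposed in \cite{HKT}. The last step of its proof is Fewster's argument \cite{Few}.

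\begin{lemma}\label{lem:pos}
For every unit vector $\Phi$ of bounded energy, $\mathsf t_2$ and $\mathsf t_4$ are real, and
\[
\liminf_{L\to\infty}\int\chi_L\,\mathsf t_4\,dy\ge\int\mathsf t_2^2\,dy .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:charge}]
Let $\Phi=h(\theta)e$ be a unit vector as in Lemma \ref{lem:shell}. By Lemma \ref{lem:ward}, $\lim_L\int\chi_L\mathsf t_2=\pi\la\Phi,P_+\Phi\ra>0$. So $\mathsf t_2\ne0$, and Lemma \ref{lem:pos} gives $\la\Phi,I_3\Phi\ra>0$. Hence $c=c_3$ satisfies $\la e,ce\ra>0$. The other claims are Proposition \ref{prop:cons} and Lemmas \ref{lem:charge} and \ref{lem:shell}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pos}]
Let $O$ be a polynomial in $j$ with smooth compactly supported kernels, and let $O^r$ be obtained by substituting $rj(rz)$ for $j(z)$. Put
\[
W_r(O)=\la U_\lambda\Phi,\widehat{O^r}\,U_\lambda\Phi\ra,\qquad e^\lambda=1/r .
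\]
These functionals are reflection positive.

They are also uniformly bounded as distributions. Indeed, $U_\lambda\Phi$ has energy $O(1/r)$ and $O^r$ lives in a strip of width $O(r)$. So by the multiple reflection bound \cite[Section 10.5]{GJ}, it suffices to bound the expectation of $n$ reflected copies of $|O^r|$ by $C^n$. This follows from (c), which gives the scale invariant estimate $\E e^{\ph(\operatorname{div}f)}\le e^{\pi\|f\|_2^2}$. Let $W$ be a limit along a sequence $r\to0$.

We claim that $W(O)=0$ if $O$ has free expectation zero in a large disc. By continuity we may assume that $O$ has a definite spin $s$. By \eqref{boost}, $W_r(O)=r^{-s}\la\Phi,\widehat{O^r}\Phi\ra$. This is $O(r^{2-\eps})$ by Lemma \ref{lem:spin} with $p=1$ and by \eqref{form}.

In the rest of this proof, colons denote Wick ordering with respect to the contraction $-\frac12(z-w)^{-2}$. The free expectation of ${:}j(z_1)\cdots j(z_n){:}$ is holomorphic. By the claim, so is its value under $W$. Also $rU_\lambda^*PU_\lambda\to P_+/2$, and therefore $W({:}T_s(y){:})=\mathsf t_s(y)$ for real $y$. In particular $\mathsf t_s$ is real.

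Wick's formula gives
\[
T_2(z)T_2(w)=\frac1{2(z-w)^4}-\frac{T_2(z)+T_2(w)}{(z-w)^2}+\mathcal R(z,w),
\]
where
\[
\mathcal R(z,w)={:}\,j(z)^2j(w)^2+\Big(\frac{j(z)-j(w)}{z-w}\Big)^2{:}\,.
\]
By reflection positivity, the boundary value of $W(T_2(z)T_2(w))-\mathsf t_2(z)\mathsf t_2(w)$ on the real line is a kernel of positive type. Its regular part is smooth and symmetric.

Let $f=\chi_L^{1/2}$. Test the kernel with $f(y)e^{iky}$, and integrate over the half-line of $k$ on which the singular terms decay. By symmetry, the regular part contributes $\pi\int\chi_L(W(\mathcal R(y,y))-\mathsf t_2^2)\,dy$. The singular terms contribute
\[
O\big(\|f''\|_2^2+\|f\mathsf t_2\|_2\|f''\|_2\big)=O(L^{-1}).
\]
Hence $\int\chi_LW({:}j^4+(\partial j)^2{:})\ge\int\chi_L\mathsf t_2^2-o(1)$. The same argument for the field $\partial j$ gives $\int\chi_LW({:}(\partial j)^2{:})\ge-o(1)$. We add $Q^2$ times the second inequality to the first and apply Fatou's lemma.
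\end{proof}

\section{Factorised scattering: proof of Theorem \ref{thm:main}}

By Theorems \ref{thm:AC} and \ref{thm:charge}, $S$ is unitary and commutes with $P_\pm$ and $I=d\Gamma(cP_+^3)$. The space $\fh_1$ is a direct sum of finite-dimensional joint eigenspaces of $M$ and $c$. We call the pair of eigenvalues the \emph{type} of a particle.

\subsection{Two particles}

Consider incoming particles of types $(M_1,c_1)$ and $(M_2,c_2)$, with $\theta_1>\theta_2$. If the slower one carries the fraction $y$ of $P_+$, then
\begin{equation}\label{two}
P_+P_-=\frac{M_1^2}{1-y}+\frac{M_2^2}y,\qquad\frac I{P_+^3}=c_1(1-y)^3+c_2y^3 .
\end{equation}
So on these states $I=F(P_+,P_-)$, where $F$ is real analytic for $P_+P_->(M_1+M_2)^2$. The outgoing state obeys the same relation.

Decompose the outgoing state by particle number $n$, by masses $M_i'\in\Sigma$, and by the spectral values $c_i'$ of $c$. Almost all of these values are positive, because $c$ is positive and injective. The total mass has continuous spectrum, so $n\ge2$. In a component that occurs, $I=F$ holds on a set of rapidities of positive measure. By analyticity it holds on an open set.

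Suppose that $n\ge3$. Then $dI$, $dP_+$ and $dP_-$ are linearly dependent on that set. So the determinant with rows $(c_i'M_i'^2e^{3\theta_i},e^{\theta_i},e^{-\theta_i})$, $i=1,2,3$, vanishes identically. This is false, and hence $n=2$.

The two functions of $P_+P_-$ defined by \eqref{two}, for the incoming and the outgoing types, agree on an interval. So they agree for all large values. The first four coefficients of the expansion at infinity determine $c_1$, $M_2$, $M_1$ and $c_2$ in turn. Thus both types are preserved, and then $P_\pm$ determine both rapidities.

The same argument applies to $S^*$. So $S$ acts on two particles as multiplication by a unitary matrix that preserves their types. The wave operators for isolated shells are Lorentz covariant \cite{Ara}, so this matrix is a function $S_{12}(\theta_1-\theta_2)$.

\subsection{Many particles}

Fix $n$ types. Applying $e^{-irI}$ with $r$ large places particle $j$, at time $t=r\tau$, near the position
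\[
r(v_j\tau+d_j),\qquad v_j=\tanh\theta_j,\qquad d_j=\frac{3c_jM_j^2e^{3\theta_j}}{\cosh\theta_j}.
\]
The lines $i$ and $j$ cross at $\tau_{ij}=-(d_i-d_j)/(v_i-v_j)$. Because every $c_j$ is nonzero, $\tau_{ij}$ is a nonconstant analytic function of each of its two variables. So for almost all rapidities the crossing times are distinct. It therefore suffices to treat amplitudes $\psi$ supported in a small box of rapidities on which the ranges of the $\tau_{ij}$ are disjoint.

The shells are isolated and of finite multiplicity. So, if the box is small, a smooth $\psi$ equals $\Gamma_\otimes f$ for a smooth wave function $f$ supported near the shells. Let $f_\tau$ be $f$ multiplied by the phase of $e^{-ir(\tau H+I)}$, regarded as a function of the $k_j$. Put
\[
\mathsf V_\tau\psi=e^{ir\tau H}\Gamma f_\tau .
\]

Away from the crossing times, the points of $f_\tau$ are at distances of order $r(1+|\tau|)$, up to rapidly decaying tails. Then only pairings survive in \eqref{gram}. Hence $\mathsf V_\tau$ is asymptotically isometric as $r\to\infty$. Its derivative in $\tau$ is $O((r+r|\tau|)^{-\infty})$, because that derivative vanishes for $\Gamma_\otimes$.

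Up to $o(1)$, the vector $\mathsf V_\tau\psi$ is therefore constant between crossings. It equals $\Win e^{-irI}\psi$ before the first crossing, and $\Wout e^{-irI}\psi$ after the last. These statements extend to square integrable amplitudes by approximation, with the limit $r\to\infty$ taken first.

Let $[\tau_-,\tau_+]$ contain the range of $\tau_{ij}$ in its interior and avoid the other ranges. We claim that
\begin{equation}\label{cross}
\mathsf V_{\tau_-}\psi=\mathsf V_{\tau_+}S_{ij}\psi+o(1).
\end{equation}

Give $i$ and $j$ a common colour, and give every other particle a colour of its own. Let $\Xi$ be obtained from $e^{-irI}\psi$ by applying $\Win$ to the pair. By the two-particle result, $\Xi$ is also obtained from $e^{-irI}S_{ij}\psi$ by applying $\Wout$ to the pair.

During $[\tau_-,\tau_+]$ the lines of different colours stay apart. So at a fine resolution the joining symbol $\beta$ equals one near these configurations. As in \eqref{wkb}, the vector
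\[
e^{ir\tau H}\Op_r(\beta)\,\Xi_{r\tau}
\]
equals the left side of \eqref{cross} at $\tau_-$ and the right side at $\tau_+$, up to $o(1)$. By Lemma \ref{lem:calc}, its derivative in $\tau$ has norm $\|\Op_r(\cD\beta)\Xi_{r\tau}\|+O(r^{-1})$, which is bounded.

Fix $\tau$. The set $\{\tau_{ij}=\tau\}$ has measure zero. So, up to a small error, $\psi$ splits into a part with $\tau_{ij}>\tau$ and a part with $\tau_{ij}<\tau$. We describe the first by the incoming wave function of the pair and the second by the outgoing one. Both are concentrated where $\cD\beta=0$. The derivative thus tends to zero for every $\tau$, and dominated convergence proves \eqref{cross}.

Applying \eqref{cross} at each crossing gives
\[
\Win e^{-irI}\psi=\Wout e^{-irI}\prod S_{ij}\,\psi+o(1),
\]
with the factors ordered by their crossing times. Since $S$ commutes with $I$, the norm of the error does not depend on $r$. It is therefore zero, and $S\psi=\prod S_{ij}\psi$.

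Replacing $I$ by $-I$ reverses the order of the crossings. For $n=3$ this is the Yang--Baxter equation. For general $n$, the order of the crossings is a reduced word for the permutation that reverses $\{1,\dots,n\}$. Any two such words are related by braid and commutation moves, so the product equals the lexicographic one. \qed

\end{document}
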